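\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}\newcommand{\VV}{\mathbb V}\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}\newcommand{\GG}{\mathbb G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\sZ}{\mathsf Z}\newcommand{\se}{\mathsf e}\newcommand{\sg}{\mathsf g}
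\newcommand{\ii}{\mathrm i}\newcommand{\dif}{\mathrm d}\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}\newcommand{\TV}{\mathrm{TV}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Strong Feller property and large deviations for a stochastic
reaction-diffusion equation driven by degenerate subordinate Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cubic reaction-diffusion equation on the circle, driven by a
Brownian motion subordinated by an $\alpha/2$-stable subordinator. The index
$\alpha\in(0,2]$ is arbitrary, and the Fourier amplitudes of the noise are only
square summable. We prove that the occupation measure obeys a large deviation
principle in the $\tau$-topology, uniformly in the initial law, if and only if
the forced frequencies have greatest common divisor one and are not all odd.
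The same condition is necessary and sufficient for the strong Feller property,
and for uniform exponential ergodicity in total variation. In particular, all
three properties hold when only four Fourier modes are forced, including in the
Brownian case.
\end{abstract}

\noindent\textbf{Keywords}: Stochastic reaction-diffusion equation; Degenerate
noise; Strong Feller property; Large deviation principle (LDP); Occupation measure.

\noindent\textbf{Mathematics Subject Classification}: 60F10, 60H15, 60G52, 93B05.

\section{Introduction}

This paper concerns the long time behavior of the equation
\begin{equation}\label{e:main}
\dif X-\partial_\xi^2X\,\dif t-\Pi(\kappa X-X^3)\,\dif t=Q_\beta\,\dif L_t,
\qquad \xi\in\T:=\R/\Z .
\end{equation}
Here $\kappa\in\R$, and $L$ is a cylindrical Brownian motion subordinated by an
$\alpha/2$-stable subordinator. The operator $Q_\beta$ multiplies the $k$-th
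Fourier mode by $\beta_k$, and $\Pi$ is either the identity or the projection
onto functions of mean zero.

Wang and Xu \cite{WX} studied the mean zero equation with $\kappa=1$. They
proved the strong Feller property, irreducibility, and a Donsker--Varadhan LDP in
the $\tau$-topology which is uniform over all initial laws. Their assumptions are
\begin{equation}\label{e:WX}
1<\alpha<2,\qquad c|k|^{-\theta}\le|\beta_k|\le C|k|^{-\theta'}\ \ (k\ne0),
\qquad \tfrac32<\theta'\le\theta<2 .
\end{equation}
We determine exactly when these conclusions hold. Let $0<\alpha\le2$ and
$\sum_k\beta_k^2<\infty$, and suppose that the set $\cZ$ of forced frequencies is
symmetric. Then the answer depends only on $\cZ$: its greatest common divisor must
be $1$, and it must contain an even integer. No lower bound on the nonzero
amplitudes is needed, and $\cZ$ may be finite.

The main difficulty is the strong Feller property. For nonlinear equations of
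this type it is known when all modes, or all but finitely many, are forced with
amplitudes obeying a polynomial lower bound; see \cite{EH,DXZ,WX}. For finitely
many forced modes, Hairer and Mattingly \cite{HM06,HM11} introduced the weaker
asymptotic strong Feller property. This leads to unique ergodicity and to mixing in
Wasserstein distances, but not in total variation. We refer to \cite{PHZ} for the
Ginzburg--Landau equation with four forced modes, to \cite{PZZ} for degenerate pure
jump noise, and to \cite{LXZ,LX2} for localized noise. The closest result on the
strong Feller property itself is due to Liu and Xiang \cite{LX1}. It concerns the
linear heat equation driven by one Brownian motion, whose spatial profile must
charge every Fourier mode. We know of no earlier proof of the strong Feller
property for a nonlinear SPDE forced on finitely many modes.

The literature on large deviations divides in the same way. The LDPs in the
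$\tau$-topology in \cite{Gou,WXX,WX,KM} rest on Wu's criterion \cite{Wu} and on
the strong Feller property. For highly degenerate white noise, Nersesyan, Peng and
Xu \cite{NPX} proved an LDP for the Navier--Stokes system in the weak topology.
That topology does not cover discontinuous observables, such as the fraction of
time spent in a Borel set.

We prove that the first $m$ modes of the linearized equation can be controlled,
with high probability, at a cost $\exp(Cm^{8/5})$. The heat flow damps the other
modes at rate $m^2$, so the control can be repeated at higher and higher
frequencies within a finite time. To bound the cost, we construct one large
\emph{complex} forcing along which the cost is polynomial in $m$. We then carry this
information to the typical real forcing by a plurisubharmonic function.

Several ingredients come from earlier work. Conditioning on the subordinator is
as in \cite{Zh,DXZ}. The alternation of control and dissipation is due to Lebeau
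and Robbiano \cite{LR}, and the regularized control of Section \ref{s:SF} to
\cite{HM06}. Analyticity in the noise, and couplings by a change of variables,
were used for bounded degenerate noise in \cite{KNS}. Lemma \ref{l:gap} is the
spectral gap argument for inertial manifolds \cite{FST}. Irreducibility is
obtained by the saturation method of \cite{AS,GHM}.

Section 2 describes the model and states the results. The strong Feller property
is proved in Section 3 and irreducibility in Section 4. Section 5 contains the
LDP and the necessity of our condition. The letters $C,c$ denote positive constants
which depend only on $\alpha,\beta,\kappa,\Pi$ and may change at each occurrence.

\section{The model and the results}

Let $\Pi u=u$ or $\Pi u=u-\int_\T u$, and accordingly let $\Z_\Pi=\Z$ or
$\Z_\Pi=\Z\setminus\{0\}$. Put
\[
\HH:=\Pi L^2(\T),\qquad \VV:=\Pi H^1(\T),\qquad \BB:=\Pi C(\T).
\]
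We write $\|\cdot\|$ for the $L^2$ norm, $|\cdot|$ for the supremum norm, and
$\|\cdot\|_{p,t}$ for the norm of $L^p(0,t;C(\T))$. Let $A=-\partial_\xi^2$,
$\lambda_k=4\pi^2k^2$ and $\se_k(\xi)=e^{2\pi\ii k\xi}$. The real orthonormal basis
$(e_k)_{k\in\Z_\Pi}$ of $\HH$ is given by $e_0=1$, $e_k=\sqrt2\cos2\pi k\xi$ and
$e_{-k}=\sqrt2\sin2\pi k\xi$ for $k>0$. Let $\pi_j$ be the orthogonal projection
onto $\HH_j:=\operatorname{span}\{e_k:|k|\le j\}$, and $\pi^j:=I-\pi_j$.

Let $W$ be a cylindrical Brownian motion on $\HH$. Let $S$ be an independent
subordinator with $\E e^{-\eta S_t}=e^{-t\eta^{\alpha/2}}$, so that $S_t=t$ when
$\alpha=2$. Put $L_t=W_{S_t}$ and $Q_\beta e_k=\beta_ke_k$. Throughout we assume
\begin{equation}\label{e:A}
0<\alpha\le2,\qquad \sum_k\beta_k^2<\infty,\qquad
\cZ:=\{k\in\Z_\Pi:\beta_k\neq0\}=-\cZ .
\end{equation}
The summability condition says precisely that $Q_\beta L$ takes values in $\HH$.
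With $N(u):=\Pi(\kappa u-u^3)$, the solution of \eqref{e:main} started at
$x\in\HH$ is $X^x=Y^x+Z$, where
\begin{equation}\label{e:Y}
Z_t:=\int_0^te^{-(t-r)A}Q_\beta\,\dif L_r,\qquad
\dot Y^x+AY^x=N(Y^x+Z),\quad Y^x_0=x .
\end{equation}
Given $S$, the process $Z$ is the convolution of a contraction semigroup with a
square integrable martingale, so it is c\`adl\`ag in $\HH$ \cite{Kot}. By Lemma
\ref{l:Z} below and the method of monotone operators \cite{Lions}, the equation for
$Y^x$ has pathwise a unique variational solution, which is continuous in $\HH$.
Thus $X$ is a c\`adl\`ag Markov process on $\HH$. We denote its semigroup by $P_t$.
Our condition on the noise is
\begin{equation}\tag{G}\label{G}
\gcd\cZ=1\quad\text{and}\quad \cZ\text{ contains an even integer.}
\end{equation}

The first result concerns smoothing and ergodicity. We use the normalization
$\|\mu-\mu'\|_\TV=\sup_\Gamma|\mu(\Gamma)-\mu'(\Gamma)|$.

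\begin{theorem}\label{t:erg}
If \eqref{G} holds, then:
\begin{itemize}
\item[(i)] $P_t$ is strong Feller for every $t>0$. More precisely, for all small
$\e>0$ and all $t\ge C(\log1/\e)^{-c}$,
\[
\sup_{\|x-y\|\le\e}\|P_t(x,\cdot)-P_t(y,\cdot)\|_\TV\le C(\log1/\e)^{-c}.
\]
\item[(ii)] $P_t(x,O)>0$ for all $t>0$, $x\in\HH$ and nonempty open $O\subset\HH$.
\item[(iii)] There is a unique invariant probability measure $\mu_*$, and
\[
\sup_{x\in\HH}\|P_t(x,\cdot)-\mu_*\|_\TV\le Ce^{-ct}.
\]
\end{itemize}
If \eqref{G} fails, then no $P_t$ is strong Feller, and there are $x,y$ such that
$P_t(x,\cdot)$ and $P_t(y,\cdot)$ are mutually singular for all $t$.
\end{theorem}

Let $\cL_t:=t^{-1}\int_0^t\delta_{X_r}\dif r$ be the occupation measure. The
$\tau$-topology on the space $\cM_1(\HH)$ of probability measures is generated by
the maps $\mu\mapsto\int f\dif\mu$ with $f$ bounded and Borel. The second result
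is the LDP.

\begin{theorem}\label{t:ldp}
If \eqref{G} holds, then the Donsker--Varadhan entropy $J$ of \eqref{e:J} has the
following properties:
\begin{itemize}
\item[(a1)] $\{J\le a\}$ is $\tau$-compact for every $a\ge0$;
\item[(a2)] for every $\tau$-open set $G$,
\[
\liminf_{t\to\infty}\frac1t\log\inf_{\nu\in\cM_1(\HH)}\PP_\nu(\cL_t\in G)\ge-\inf_GJ;
\]
\item[(a3)] for every $\tau$-closed set $F$,
\[
\limsup_{t\to\infty}\frac1t\log\sup_{\nu\in\cM_1(\HH)}\PP_\nu(\cL_t\in F)\le-\inf_FJ.
\]
\end{itemize}
If \eqref{G} fails, then no function $J:\cM_1(\HH)\to[0,\infty]$ satisfies both
{\rm(a2)} and {\rm(a3)}.
\end{theorem}

\begin{remark}
Condition \eqref{G} holds for $\cZ=\{\pm1,\pm2\}$, and for $\cZ=\{0,\pm1\}$ when
$\Pi=I$. Assumption \eqref{e:WX} implies \eqref{e:A} and \eqref{G}, so both main
theorems of \cite{WX} are special cases. In that paper the projection $\Pi$ is
left implicit; it is needed because $u^3$ need not have mean zero when $u$ does.
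We do not claim that the modulus of continuity in (i) is optimal.
\end{remark}

\section{Strong Feller property}

\subsection{Preliminary estimates}

Fix $q:=100$. This subsection does not use \eqref{G}. Recall that $S_t$ has the
law of $t^{2/\alpha}S_1$ and that $\E S_1^{\alpha/4}<\infty$. Moreover,
\begin{equation}\label{e:clock}
\PP(S_h\le h^{4/\alpha})\le e\,\E\exp(-h^{-4/\alpha}S_h)=e^{1-1/h}.
\end{equation}

\begin{lemma}\label{l:Z}
For $0<t\le1$ we have $\E\|Z\|_{q,t}^{\alpha/2}\le Ct^{1/2}$ and
$\E|Z_t|^{\alpha/2}\le C$.
\end{lemma}

\begin{proof}
Given $S$, the coefficients of $Z_t$ are independent centered Gaussian variables
with variances $\beta_k^2\int_0^te^{-2\lambda_k(t-r)}\dif S_r$. We use the Sobolev
embedding $H^{1/q,2q}(\T)\subset C(\T)$, Gaussian moment bounds, and the inequality
$(1+\lambda)^{1/q}e^{-2\lambda r}\le Cr^{-1/q}$ for $r\le1$. They give
\[
\E\big[|Z_t|^q\,\big|\,S\big]\le C\Sigma_t^{q/2},\qquad
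\Sigma_t:=\int_0^t(t-r)^{-1/q}\dif S_r .
\]
By Minkowski's inequality, $\|\Sigma\|_{L^{q/2}(0,t)}\le CS_t$. Also $\Sigma_t$ has
the law of $c_tS_1$, with $c_t=(\int_0^tr^{-\alpha/2q}\dif r)^{2/\alpha}\le C$.
Both claims follow from Jensen's inequality.
\end{proof}

\begin{lemma}\label{l:apriori}
For all $x,y\in\HH$ and $t\ge0$,
\begin{equation}\label{e:lip}
\|X^x_t-X^y_t\|\le e^{\kappa t}\|x-y\| .
\end{equation}
If $0<t\le1$ and $R:=t^{-1}+\|Z\|_{q,t}$, then
\[
\sup_{t/2\le r\le t}\|Y^x_r\|_\VV\le CR^C,\qquad |X_t^x-X_t^y|\le CR^C\|x-y\|.
\]
\end{lemma}

\begin{proof}
The difference $v=X^x-X^y$ solves
\begin{equation}\label{e:diff}
\dot v+Av=\Pi(Vv),\qquad V=\kappa-(X^x)^2-X^xX^y-(X^y)^2\le\kappa,
\end{equation}
which gives \eqref{e:lip}. Test \eqref{e:Y} with $Y$ and with $AY$. By Young's
inequality and $\|Y\|_{L^6}^6\le C\|Y\|^4\|Y\|_\VV^2$,
\[
\frac{\dif}{\dif r}\|Y\|^2+\|Y\|_\VV^2+\|Y\|^4\le C(1+|Z|^4),\qquad
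\frac{\dif}{\dif r}\|\partial_\xi Y\|^2\le C(1+\|Y\|^4\|Y\|_\VV^2+|Z|^6).
\]
Comparison with $\dot a=-a^2$ gives $\|Y_r\|^2\le r^{-1}+C\int_0^r(1+|Z|^4)$, and
then $\int_{t/4}^t\|Y\|_\VV^2\le CR^4$. Hence $\|Y_{r_0}\|_\VV^2\le CR^5$ for some
$r_0\in[t/4,t/2]$. Integrating the second inequality from $r_0$ proves the bound on
$Y$. Consequently $V$ has norm at most $CR^C$ in $L^2(t/2,t;C(\T))$. The last claim
now follows from \eqref{e:lip} and
\[
|v_t|\le Ct^{-1/4}\|v_{t/2}\|+C\int_{t/2}^t(t-r)^{-1/4}|V_r|\,\|v_r\|\,\dif r .
\qedhere
\]
\end{proof}

We shall need complex solutions, and we keep the same symbols for the complexified
spaces. Let $x\in\BB$ and $\sZ\in L^q(0,t_0;\BB)$ be complex, with $t_0\le1$. A
\emph{solution with data $(x,\sZ)$} is a function $u=\sZ+Y$, where
$Y\in C([0,t_0];\BB)$ and
\begin{equation}\label{e:mild}
Y_t=e^{-tA}x+\int_0^te^{-(t-r)A}N(u_r)\,\dif r .
\end{equation}
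For real $x$ and $\sZ=Z$ it coincides with $X^x$. We denote by
$U_{r,t}\in\mathcal L(\HH)$ the propagator from time $r$ to time $t$ of the
linearized equation $\dot v+Av=\Pi((\kappa-3u^2)v)$. For real $u$ we have
$\|U_{r,t}\|\le e^{|\kappa|}$.

\begin{lemma}\label{l:hol}
The solution is unique. The set of data for which it exists is open, and $Y$ and
$U_{r,t}$ are holomorphic on this set. If $R\ge1$, $|x|\le R$,
$\|\sZ\|_{q,t_0}\le R$ and $R^2t_0^{9/10}\le c$, then the solution exists and
\[
\sup_t|Y_t-e^{-tA}x|\le CR^3t_0^{9/10}\le R .
\]
\end{lemma}

\begin{proof}
Uniqueness follows from Gronwall's lemma. The right side of \eqref{e:mild} is a
continuous polynomial map of $(x,\sZ,Y)$, and its derivative in $Y$ is a Volterra
operator. So the holomorphic implicit function theorem applies. The propagator is
given by a locally uniformly convergent Dyson series. Finally, on the ball
$\sup_t|Y_t|\le2R$, H\"older's inequality bounds the integral in \eqref{e:mild} by
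$CR^3t_0^{9/10}$ and its Lipschitz constant by $CR^2t_0^{9/10}$.
\end{proof}

\begin{lemma}\label{l:gap}
Let $j\ge1$ and $t>0$. Let $U$ be the propagator over $[0,t]$ of
$\dot v+Av=\Pi(Vv)$, where $V$ is complex and $\|V\|_{2,t}\le\sqrt j/20$. Then
\begin{equation}\label{e:slow}
\|\pi^jUf\|\le\|\pi_jUf\|,\qquad\|f\|\le2e^{\lambda_{j+1}t}\|\pi_jUf\|
\qquad(f\in\HH_j).
\end{equation}
The projection $\cP:=(\pi_jU|_{\HH_j})^{-1}\pi_jU$ of $\HH$ onto $\HH_j$ satisfies
\begin{equation}\label{e:fast}
\|\cP y-\pi_jy\|\le\tfrac1{10}\|\pi^jy\|,\qquad
\|U(y-\cP y)\|\le2e^{-\lambda_jt}\|y\|\qquad(y\in\HH).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=(\lambda_j+\lambda_{j+1})/2$, $\tilde v_r=e^{\mu r}v_r$ and
$M=\sup_r\|\tilde v_r\|$. Then
\begin{align*}
\pi^j\tilde v_r&=e^{-r(A-\mu)}\pi^jv_0
 +\int_0^re^{-(r-r')(A-\mu)}\pi^j\Pi(V\tilde v)\,\dif r',\\
\pi_j\tilde v_r&=e^{(t-r)(A-\mu)}\pi_j\tilde v_t
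 -\int_r^te^{(r'-r)(A-\mu)}\pi_j\Pi(V\tilde v)\,\dif r' .
\end{align*}
The spectrum of $A$ is at distance at least $j$ from $\mu$. So the norms of the two
integrals add up to at most $M\int e^{-j|r-r'|}|V_{r'}|\dif r'\le M/20$, and
\[
M\le\tfrac{20}{19}\big(\|\pi^jv_0\|+e^{\mu t}\|\pi_jv_t\|\big).
\]
If $v_0=f\in\HH_j$, then $\|f\|\le M$ and $e^{\mu t}\|\pi^jv_t\|\le M/20$. This
gives \eqref{e:slow}. If $v_0=y-\cP y$, then $\pi_jv_t=0$ and $\pi^jv_0=\pi^jy$.
Hence $\|\pi_jv_0\|\le M/20$ and $\|v_t\|\le e^{-\mu t}M$, which gives
\eqref{e:fast}.
\end{proof}

\begin{lemma}\label{l:psh}
Let $d\le4$, and let $\varphi\le0$ be plurisubharmonic in
$\{w\in\C^d:\max_i|w_i|<2R\}$. Then
$\int_{[-R,R]^d}|\varphi|\le CR^d|\varphi(w)|$ whenever $\max_i|w_i|\le R$.
\end{lemma}

\begin{proof}
By scaling, and by treating the variables one after another, we may take $R=d=1$
and $\varphi\not\equiv-\infty$. The Riesz representation \cite{Ran} gives
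$-\varphi=\varphi_0+\int G(\cdot,z)\mu(\dif z)$. Here $\varphi_0\ge0$ is harmonic,
$\mu\ge0$, and $G$ is the Green function of the disc of radius $2$. Apply Harnack's
inequality to $\varphi_0$, and use
$\int_{-1}^1G(x,z)\dif x\le C(2-|z|)\le C'G(w,z)$.
\end{proof}

\subsection{A complex control}

From now until the end of Section \ref{s:suff} we assume \eqref{G}. Fix a finite
symmetric set $\cZ_0\subset\cZ$ satisfying \eqref{G}, and a positive
$k_*\in\cZ_0$. Let $K:=\operatorname{span}\{e_k:k\in\cZ_0\}$, and let $K_\C$ be its
complexification. For a function $V$, we write $\Pi V$ also for the operator
$v\mapsto\Pi(Vv)$ on $\HH$. Let $\mathcal T$ be the torus of all functions
$\zeta=\sum_{k\in\cZ_0}\zeta_k\se_k$ with $|\zeta_k|=1$, and $\dif\zeta$ its Haar
measure.

\begin{lemma}\label{l:path}
For every $l\in\Z_\Pi$ there is a sequence $l_0,\dots,l_p=l$ in $\Z_\Pi$ with
$l_0\in\cZ_0$ and all increments in $\cZ_0+\cZ_0$. Moreover, there are a monomial
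$\mathsf p_l$ in the $\zeta_k$ and a constant $c_l$ such that
\begin{equation}\label{e:low}
\se_l=c_l\int_{\mathcal T}\overline{\mathsf p_l(\zeta)}\,
\exp(\Pi\zeta^2)\se_{l_0}\,\dif\zeta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{G}, the group generated by the symmetric set $\cZ_0+\cZ_0$ contains $2$
and an odd number, so it is $\Z$. For $l\ge0$, start at $l_0=k_*$, write $l-l_0$ as
a sum of increments, and take the positive increments first. The sequence then stays
at or above $\min(k_*,l)$. The case $l<0$ is symmetric.

Let $\mathsf p_l$ be the product of the $2p$ variables $\zeta_k$ used by the
increments. Its coefficient in $\exp(\Pi\zeta^2)\se_{l_0}$ is $\se_l/p!$ times the
number of orderings of these $2p$ indices for which the sequence stays in $\Z_\Pi$.
This number is positive.
\end{proof}

Let $m$ be a large integer. Constants do not depend on $m$, and all statements in
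the rest of this section are made for $m$ large enough. Put
\[
s:=4^{-\lceil\log^2m\rceil},\qquad\delta:=s^{1/2},\qquad h:=s^7,\qquad
\Lambda:=m^{8/5},\qquad T:=\delta+4\Lambda/\lambda_m .
\]
Every power of $m$ is negligible compared with every positive power of $1/s$, and
the latter is negligible compared with $e^{c\Lambda}$. Also $2T\le m^{-2/5}$. We
write $a\lesssim b$ for $a\le m^Cb$.

Divide the \emph{window} $(0,\delta]$ into $n=\delta/h$ \emph{cells}
$(t_{i-1},t_i]$, where $t_i=ih$. The path of $S$ is almost surely strictly
increasing. Fix such a path, and for $g=(g_i)\in K_\C^n$ define
\[
\chi_i(t):=\frac{S_{t\wedge t_i}-S_{t\wedge t_{i-1}}}{S_{t_i}-S_{t_{i-1}}},\qquad
\psi^g:=\sum_i\chi_ig_i,\qquad
Z^g_t:=\psi^g_t-\int_0^tAe^{-(t-r)A}\psi_r^g\,\dif r .
\]
Thus $Z^g$ is the convolution of $e^{-tA}$ with $\dif\psi^g$, and
$\sup_{t\le1}|Z^g_t|\le C\sup_t|\psi_t^g|$. We give $K^n_\C$ the norm of $\HH^n$.
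When $Z^g$ is added to the data of a solution $u$, the derivative of $u_\delta$ in
$g$ is
\[
\cD g:=\sum_i\int U_{t,\delta}\,g_i\,\dif\chi_i(t).
\]

The controls in the next proposition take the solution on large excursions and
bring it back. During these excursions the linearized equation is cheap to control.

\begin{proposition}\label{p:control}
There are $g^{(1)},g^{(2)}\in K_\C^n$ of norm at most $s^{-5}$ with the following
property. Let $|x|\le m^{1/8}$ and $\|\sZ\|_{q,\delta}\le s^{1/10}$. Let
$g=z_1g^{(1)}+z_2g^{(2)}$, where
\[
\text{\rm(I)}\ \ z_1=0,\ |z_2|\le2,\qquad\text{or}\qquad
\text{\rm(II)}\ \ |z_1|\le1+\tfrac1{4m},\ z_2=1 .
\]
Then $\psi^g=0$ on $[\delta,\infty)$, the solution $u$ with data $(x,\sZ+Z^g)$
exists on $[0,\delta]$, and
\begin{equation}\label{e:return}
|(u-\sZ)_\delta-e^{-\delta A}x|\le s^c,\qquad
\|U_{0,\delta}-e^{-\delta A}\|\le s^c,\qquad\|\cD\|\le s^{-4}.
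\end{equation}
If $z_1=z_2=1$, then for every $f\in\HH_{2m}$ there is $g'\in K_\C^n$ with
\begin{equation}\label{e:cheap}
\|g'\|\lesssim\|f\|,\qquad\|\cD g'-f\|\le\|f\|/10 .
\end{equation}
\end{proposition}

\begin{proof}
\step1 (The control and a model equation.) A \emph{block} has parameters
$\omega\in[0,2\pi]$, $\zeta\in\mathcal T$ and a sign. Put
\begin{gather*}
f_\omega:=\big(\tfrac12(1-\tfrac1m)\big)^{1/2}e^{\ii\omega/2}\se_{\pm k_*},\\
\gamma_1:=\sqrt{-\ii\pi/2}\,\cos2\pi k_*\xi,\qquad
\gamma_2:=\sqrt{-\ii\pi/2}\,\sin2\pi k_*\xi .
\end{gather*}
The block consists of nine consecutive time intervals,
\[
\mathrm F,\ \ \mathrm O(\zeta),\ \ \text{a marked cell},\ \ \mathrm O(\ii\zeta),\ \
\mathrm O(\gamma_1),\ \ \mathrm O(\gamma_2),\ \ \mathrm F,\ \
\mathrm O(\ii\gamma_1),\ \ \mathrm O(\ii\gamma_2).
\]
An interval F has length $s$, and an interval $\mathrm O(\gamma)$ has length $s^3$.
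We take one block for each sign and each point $(\omega,\zeta)$ of a uniform grid of
mesh $2\pi m^{-C_0}$, where the integer $C_0$ is fixed in Step 4. We place the blocks
one after another from time $0$. Their total length is $\lesssim s$, so they end
before the last cell.

Define two step functions. Let $\phi_1=s^{-1/2}f_\omega$ on each block. Let
$\phi_2=\pm(3s^3)^{-1/2}\gamma$ on each $\mathrm O(\gamma)$, with the sign changing
after every time $s^5$. Elsewhere both vanish. They are constant on cells. Let
$g^{(j)}_i$ be the value of $\phi_j$ on cell $i$ minus its value on cell $i-1$, the
latter being $0$ if $i=1$. Then $\|g^{(j)}\|\le C\sqrt n\,s^{-3/2}\le s^{-5}$.

Put $\phi=z_1\phi_1+z_2\phi_2$. The path $\psi^g$ equals $\phi$, except on the cells
that follow a jump of $\phi$. There it is a convex combination of the two values. In
particular $\psi^g=0$ on $[\delta,\infty)$.

On each block, define $w$ and $V$ as follows. The function $w$ starts at
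$z_1s^{-1/2}f_\omega$, and
\[
\begin{array}{lll}
\dot w=-\Pi(w^3),&V=3w^2&\text{on F},\\[2pt]
\dot w=-\Pi(Vw),&V=3(z_2\phi_2)^2=s^{-3}z_2^2\gamma^2&\text{on }\mathrm O(\gamma),\\[2pt]
\dot w=0,&V=0&\text{on the marked cell}.
\end{array}
\]
Outside the blocks put $w=V=0$. Let $M_t$ solve $\dot M=-(\Pi V)M$ with $M_0=I$.

We claim that $w$ and $M$ return to their initial values at the end of each block.
An interval $\mathrm O(\gamma)$ acts on both by $\exp(-z_2^2\Pi\gamma^2)$. So
$\mathrm O(\ii\zeta)$ cancels $\mathrm O(\zeta)$. Since
$\Pi\gamma_1^2+\Pi\gamma_2^2=-\frac{\ii\pi}2I$, these two operators commute. Hence
$\mathrm O(\gamma_1),\mathrm O(\gamma_2)$ act together as the scalar
$e^{\ii\pi z_2^2/2}$, and the last two intervals act as its inverse. This proves the
claim in case (I), where $w=0$.

In case (II) we have $2|z_1f_\omega|^2\le1-\frac1{2m}$. At time $\vartheta s$ after
the start of the first F,
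\begin{equation}\label{e:w}
w=s^{-1/2}z_1f_\omega\,(1+2\vartheta z_1^2f_\omega^2)^{-1/2},\qquad0\le\vartheta\le1 .
\end{equation}
Indeed, the frequencies of this function all have the same strict sign, so $\Pi$
leaves $w^3$ unchanged. Before the second F, the state is multiplied by $\ii$. On
the second F it therefore equals $\ii$ times \eqref{e:w} at $1-\vartheta$, and $V$
is the time reversal of the earlier $V$ with the opposite sign. So the second F
undoes the first, for $M$ as well as for $w$. The last two intervals remove the
factor $\ii$, and the claim follows.

By \eqref{e:w}, $\int|V|\dif t\le C\log m$ over each block. Applying Gronwall's lemma
within a block, we obtain, on both $\BB$ and $\HH$,
\begin{equation}\label{e:M}
\|M_t^{\pm1}\|\lesssim1,\qquad M_\delta=I,\qquad
\|w\|_{C^2}\lesssim s^{-1/2},\qquad\int_0^\delta\|V\|_{C^2}\,\dif t\lesssim1 .
\end{equation}

\step2 (Restoring the Laplacian.) Let $\mathbb X$ be $\BB$ or $\HH$, and let
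$\mathbb X^1$ be the space of functions in $\mathbb X$ whose derivative is in
$\mathbb X$. Since $\Pi$ commutes with $\partial_\xi$, variation of constants gives
\begin{align*}
[\partial_\xi,M_t]&=-M_t\int_0^tM_r^{-1}(\Pi V_\xi)M_r\,\dif r,\\
[\partial^2_\xi,M_t]&=-M_t\int_0^tM_r^{-1}\Pi(V_{\xi\xi}+2V_\xi\partial_\xi)M_r\,\dif r .
\end{align*}
By \eqref{e:M}, the operators $M_t^{\pm1}:\mathbb X^1\to\mathbb X^1$ and
$[\partial_\xi^2,M_t]:\mathbb X^1\to\mathbb X$ have norm $\lesssim1$.

Let $G_{r,t}$ be the propagator of $\dot v+Av=-\Pi(Vv)$, and let
$\tilde G_{r,t}:=M_te^{-(t-r)A}M_r^{-1}$. Then
\[
G_{r,t}=\tilde G_{r,t}
+\int_r^tG_{r',t}\,[\partial_\xi^2,M_{r'}]\,e^{-(r'-r)A}M_r^{-1}\,\dif r' .
\]
Since $\|e^{-tA}\|_{\mathbb X\to\mathbb X^1}\le Ct^{-1/2}$, it follows that on
$\mathbb X$
\begin{equation}\label{e:G}
\|G_{r,t}\|\lesssim1,\qquad\|G_{r,t}-\tilde G_{r,t}\|\lesssim\delta^{1/2}.
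\end{equation}

\step3 (The true solution.) Put
\[
\rho_t:=-\int_0^t\Pi(z_2\phi_2)^3\,\dif r,\qquad a:=w+z_2\phi_2,\qquad
b:=\rho+\psi^g-\phi+\sZ,
\]
and look for $u=a+b+y$. Then $u-\psi^g-\sZ=(w-z_1\phi_1)+\rho+y$, and its time
derivative must be $-A(u-\sZ)+N(u)$. By Step 1, $w-z_1\phi_1$ is continuous in time
and vanishes at $0$ and $\delta$. The same is true of $\rho$, because the sign of
$\phi_2$ alternates. So the equation for $u$ is equivalent to
$\dot y+Ay+\Pi(Vy)=\mathcal R(y)$ with $y_0=x$, where
\begin{align*}
\mathcal R(y):={}&-A(a+b-\sZ)+\kappa(a+b+y)
-\Pi\big[(w^3+3w^2z_2\phi_2)1_{\mathrm F^c}\big]\\
&-\Pi\big[(3a^2-V)y+3a^2b+3a(b+y)^2+(b+y)^3\big].
\end{align*}
Here $\mathrm F^c$ is the complement of the union of the intervals F.

Write $\|\cdot\|_p=\|\cdot\|_{p,\delta}$. The intervals F have total length
$\lesssim s$, and the remaining parts of the blocks have total length $\lesssim s^3$.
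Hence
\begin{gather*}
\|a\|_1+\|Aa\|_1\lesssim s^{1/2},\qquad\|a\|_2\lesssim1,\qquad
\|a\|_\infty\lesssim s^{-3/2},\\
\|(w^3+3w^2z_2\phi_2)1_{\mathrm F^c}\|_1\lesssim s^{1/2},\qquad
\|3a^2-V\|_1\lesssim s .
\end{gather*}
Next, $\|\rho_t\|_{C^2}\lesssim s^{-9/2}s^5=s^{1/2}$. The function $\psi^g-\phi$ has
$C^2$ norm $\lesssim s^{-3/2}$, and it vanishes outside a set of times of measure
$\lesssim s^{-2}h=s^5$. Also
$\|a^2\sZ\|_1\le\|a\|_\infty^{2/q}\|a\|_2^{2-2/q}\|\sZ\|_q\lesssim s^{1/10-3/q}$.
Therefore
\[
\|A(b-\sZ)\|_1\lesssim s^{1/2},\qquad\|b\|_3\lesssim s^{1/10},\qquad
\|a^2b\|_1\lesssim s^{1/20}.
\]
The other products are bounded by $\|ab\|_1\le\|a\|_2\|b\|_3$ and
$\|ab^2\|_1\le\|a^2b\|_1^{1/2}\|b\|_3^{3/2}$.

Thus, on any ball of $C([0,\delta];\BB)$ whose radius is a fixed power of $m$, the map
$\mathcal R$ into $L^1(0,\delta;\BB)$ has size and Lipschitz constant
$\lesssim s^{1/20}$. By \eqref{e:G} and the contraction principle, $y$ exists and
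$|y_t-G_{0,t}x|\lesssim s^{1/20}$. The same estimates give
$\|3u^2-\kappa-V\|_1\lesssim s^{1/10}$. Together with \eqref{e:G}, this yields
\begin{equation}\label{e:U}
\|U_{r,t}-M_te^{-(t-r)A}M_r^{-1}\|\le s^c .
\end{equation}
Since $(u-\sZ)_\delta=y_\delta$, $M_\delta=I$ and $\|\cD\|\lesssim\sqrt n$, we obtain
\eqref{e:return}.

\step4 (Reaching the modes.) Let $z_1=z_2=1$. Let $M^\omega$ be the value of $M$ at
the end of the first F of a block. On the marked cell,
$M_t=\exp(-\Pi\zeta^2)M^\omega$. Suppose that $g'$ has a single nonzero entry
$\se_{l_0}$, $l_0\in\cZ_0$, placed at this cell. By \eqref{e:U} and the bound for
$M_t^{-1}$ on $\VV$,
\begin{equation}\label{e:obs}
\|\cD g'-(M^\omega)^{-1}\exp(\Pi\zeta^2)\se_{l_0}\|\le s^c .
\end{equation}

Take $l\in\Z_\Pi\cap[0,2m]$ and use the blocks with the sign $+$. Write
$l=l'+2k_*p$, with $l'\in\Z_\Pi\cap[0,2k_*]$ and $0\le p\le m$. By \eqref{e:w},
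$(M^\omega)^{-1}\se_{l'}=(1+2f_\omega^2)^{3/2}\se_{l'}$; again $\Pi$ plays no role.
Hence
\[
\binom{3/2}{p}\Big(1-\frac1m\Big)^p\se_l
=\frac1{2\pi}\int_0^{2\pi}e^{-\ii p\omega}(M^\omega)^{-1}\se_{l'}\,\dif\omega .
\]
The coefficient on the left has modulus at least $cm^{-5/2}$. Insert \eqref{e:low}
for $\se_{l'}$, which involves only finitely many $l'$. We find that $\se_l$ is an
integral over $(\omega,\zeta)$ of the vectors in \eqref{e:obs}, against a weight of
size $\lesssim1$. Negative $l$ are treated with the sign $-$.

The integrand has Lipschitz constant $\lesssim1$, by \eqref{e:w} and Gronwall's lemma
on one interval F. This bound does not involve $C_0$. Choose $C_0$ so that the
Riemann sum over the grid has error at most $1/m$. By \eqref{e:obs}, there is then
$g'_l$ with $\|g'_l\|\lesssim1$ and $\|\cD g'_l-\se_l\|\le2/m$. Summing over the at
most $4m+1$ modes gives \eqref{e:cheap}.
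\end{proof}

\subsection{Control along typical trajectories}

Call the path of $S$ \emph{good} if $S_\delta\le s^{1/4}$ and
$S_{t_i}-S_{t_{i-1}}\ge h^{4/\alpha}$ for all $i$. By Markov's inequality and
\eqref{e:clock}, this has probability at least $1-Cs^{1/8}$.

Let $\sg_i$ be the $K$-component of $Q_\beta(L_{t_i}-L_{t_{i-1}})$. Given $S$, the
vector $\sg\in K^n$ is centered Gaussian, and it is independent of $Z-Z^{\sg}$. This
is the usual decomposition of a Brownian motion into increments and bridges. The
covariance $\Sigma$ of $\sg$ is diagonal. If $S$ is good, its entries are at least
$s^C$ and its trace is at most $Cs^{1/4}$.

The next lemma reduces the number of uncontrolled directions by a factor
$m^{11/20}$. In its statement, $U$ and $\cD$ are taken along $X^x$.

\begin{lemma}\label{l:stage}
Let $j\in\{m,2m\}$, and let $x$ be real with $|x|\le m^{1/8}$. Let $\FF$ be a real
subspace of $\HH$ on which $\|\pi^jv\|\le\|\pi_jv\|$, and put
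$\nu:=\dim\HH_j-\dim\FF$. With probability at least $1-m^{-c}$ the following hold.
\begin{itemize}
\item[(a)] Lemma \ref{l:gap} applies to $U_{\delta,T}$ with the cutoffs $m$ and $2m$.
\item[(b)] There is a subspace $\GG\subset\HH_j$ of codimension at most
$\nu m^{-11/20}$ such that for each $f\in\GG$ there are $v\in\FF$ and $g\in K^n$ with
\[
\|v\|+\|g\|\le e^\Lambda\|f\|,\qquad
\|U_{\delta,T}(f-U_{0,\delta}v-\cD g)\|\le e^{2\Lambda-\lambda_j(T-\delta)}\|f\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\step1 (Reduction to four Gaussian variables.) Fix a good $S$. The real and imaginary
parts of $g^{(1)},g^{(2)}$ span a subspace of $K^n$ of dimension $d\le4$. Let
$b^1,\dots,b^d$ be a basis of it which is orthonormal for
$\langle\Sigma^{-1}\cdot,\cdot\rangle$. For $w\in\C^d$ write $w\cdot b=\sum_iw_ib^i$.
Then $g^{(i)}=c^{(i)}\cdot b$ with $|c^{(i)}|\le s^{-C}$. By the Cauchy--Schwarz
inequality, $\sup_t|Z_t^{b^i}|\le Cs^{1/8}$.

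The variables $\eta_i=\langle\Sigma^{-1}\sg,b^i\rangle$ are independent standard
normal variables, and they are independent of $Z^\circ:=Z-Z^{\eta\cdot b}$. By Lemma
\ref{l:Z}, outside an event of total probability $m^{-c}$ we have
$\max_i|\eta_i|\le\log m$, $\|Z\|_{q,\delta}\le s^{1/8}$ and $\|Z\|_{q,T}\le1$. These
bounds imply
\[
\|Z^\circ\|_{q,\delta}\le s^{1/9},\qquad\|Z^\circ\|_{q,T}\le2 .
\]
Fix $Z^\circ$ satisfying the last two inequalities.

\step2 (A plurisubharmonic function.) Let $\mathcal W\subset\C^d$ be the union of
\[
\{w+z_2c^{(2)}:\max_i|w_i|\le2\log m,\ |z_2|\le2\}\quad\text{and}\quad
\{z_1c^{(1)}+c^{(2)}:|z_1|\le1+\tfrac1{4m}\}.
\]
To a point $w'\in\mathcal W$ we attach the solution $u$ with data
$(x,Z^\circ+Z^{w'\cdot b})$. Proposition \ref{p:control} applies, with
$\sZ=Z^\circ+Z^{w\cdot b}$ on the first set and $\sZ=Z^\circ$ on the second. By
\eqref{e:return} and Lemma \ref{l:hol}, $u$ extends to $[0,T]$, and
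$|u-\sZ|\le Cm^{1/8}$ on $[\delta,T]$. Thus $\kappa-3u^2$ has norm at most
$Cm^{1/4}$ in $L^2(\delta,T;C(\T))$, and Lemma \ref{l:gap} applies to $U_{\delta,T}$.
Since $u=X^x$ at $w'=\eta$, this proves (a). Let $\cP$ be the projection of that
lemma for the cutoff $j$.

Write $\FF=\{f+Ef:f\in\FF_0\}$, where $\FF_0=\pi_j\FF$ and $E:\FF_0\to\pi^j\HH$ has
norm at most $1$. Let $\FF_1$ be the orthogonal complement of $\FF_0$ in $\HH_j$. It
has dimension $\nu$. Let $\Theta:\HH_j\to\HH_j$ equal $\cP U_{0,\delta}(I+E)$ on
$\FF_0$ and the identity on $\FF_1$. By \eqref{e:return} and \eqref{e:fast},
$\|\Theta-I\|\le1/2$. With $\pi_{\FF_1}$ the orthogonal projection onto $\FF_1$, set
\[
B:=\pi_{\FF_1}\Theta^{-1}\cP\cD:K_\C^n\to\FF_1,\qquad
\varphi:=\sum_{i=1}^\nu\log\big(s^5\sigma_i(B)\big),
\]
where the $\sigma_i$ are the singular values. We have $\|B\|\le s^{-5}$, so every
term of $\varphi$ is nonpositive on $\mathcal W$. The map $B$ is holomorphic near
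$\mathcal W$, and $\prod_i\sigma_i(B)$ is the norm of its $\nu$-th exterior power.
Hence $\varphi$ is plurisubharmonic near $\mathcal W$.

\step3 (Lower bounds for $\varphi$.) If $\nu=0$ there is nothing to prove in this
step, so let $\nu\ge1$. Consider the point $c^{(1)}+c^{(2)}$. For $f\in\FF_1$ we have
$\cP f=\Theta^{-1}f=f$. So \eqref{e:cheap} provides $g'$ with
$\|g'\|\lesssim\|f\|$ and $\|Bg'-f\|\le\|f\|/2$. All $\sigma_i$ are therefore at
least $m^{-C}$, and
\[
\varphi(c^{(1)}+c^{(2)})\ge-C\nu\log^2m .
\]

We use the three circles theorem in the following form. If $\varphi_1\le0$ is
subharmonic on $|z|\le R$, and $0<\varrho<1<R$, then
\[
\max_{|z|=\varrho}\varphi_1\ge\frac{\log(R/\varrho)}{\log R}\,\varphi_1(1).
\]
Choose $\varrho=s^C$ so that $\varrho|c^{(1)}|\le1$ and $\varrho|c^{(2)}|\le1$. Apply
the inequality to $z\mapsto\varphi(zc^{(1)}+c^{(2)})$ with $R=1+\frac1{4m}$. This
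gives $w^1$ with $|w^1|\le1$ and $\varphi(w^1+c^{(2)})\ge-C\nu m\log^4m$. Apply it next
to $z\mapsto\varphi(w^1+zc^{(2)})$ with $R=2$. This gives $w^2$ with $|w^2|\le2$ and
$\varphi(w^2)\ge-C\nu m\log^6m$.

The density of $\eta$ is at most $1$. By Lemma \ref{l:psh} with $R=\log m$, and
Markov's inequality,
\[
\PP\Big(\max_i|\eta_i|\le\log m,\ \varphi(\eta)<-\tfrac12\nu m^{21/20}
\,\Big|\,S,Z^\circ\Big)\le Cm^{-1/20}\log^{10}m .
\]

\step4 (Conclusion.) Suppose that $\max_i|\eta_i|\le\log m$ and
$\varphi(\eta)\ge-\frac12\nu m^{21/20}$. At $\eta$ all the operators are real, and at
most $\nu m^{-11/20}$ singular values of $B$ are smaller than $e^{-\Lambda/2}$. Let
$\GG$ consist of those $f\in\HH_j$ for which $\pi_{\FF_1}\Theta^{-1}f$ lies in the span
of the left singular vectors belonging to the other singular values. Then $\GG$ has the
required codimension.

For $f\in\GG$, choose $g$ with $Bg=\pi_{\FF_1}\Theta^{-1}f$ and
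$\|g\|\le2e^{\Lambda/2}\|f\|$. Then $f_0:=\Theta^{-1}(f-\cP\cD g)$ lies in $\FF_0$. The
vector $v:=f_0+Ef_0$ satisfies $\|v\|\le s^{-C}e^{\Lambda/2}\|f\|$ and
\[
\cP(f-U_{0,\delta}v-\cD g)=0 .
\]
Now (b) follows from \eqref{e:fast}.
\end{proof}

We now use two windows, $(0,\delta]$ and $(T,T+\delta]$. Define $\psi^g$, $Z^g$ and
$\sg$ in $K^{2n}$ by using the cells of both. Let $\cD_1,\cD_2$ be the operators $\cD$
of the two windows, and put
\[
\widehat\cD(g_1,g_2):=U_{\delta,2T}\cD_1g_1+U_{T+\delta,2T}\cD_2g_2 .
\]

\begin{proposition}\label{p:linear}
Let $x$ be real with $|x|\le m^{1/10}$. With probability at least $1-m^{-c}$, the
following holds along $X^x$: for every $y\in\HH$ there is $g\in K^{2n}$ with
\[
\|g\|\le e^{8\Lambda}\|y\|,\qquad\|U_{0,2T}y+\widehat\cD g\|\le e^{-\Lambda}\|y\| .
\]
\end{proposition}

\begin{proof}
Recall that $\lambda_m(T-\delta)=4\Lambda$ and $\lambda_{2m}(T-\delta)=16\Lambda$.
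Apply Lemma \ref{l:stage} with $j=2m$ and $\FF=\{0\}$. We obtain a subspace
$\GG\subset\HH_{2m}$ of codimension at most $(4m+1)m^{-11/20}\le m^{1/2}$. Put
\[
\FF:=U_{\delta,T}(\GG\cap\HH_m).
\]
By \eqref{e:slow} with the cutoff $m$, we have $\dim\FF\ge\dim\HH_m-m^{1/2}$ and
$\|\pi^mv\|\le\|\pi_mv\|$ on $\FF$. Moreover $\|f\|\le e^{5\Lambda}\|v\|$ if
$v=U_{\delta,T}f$ and $f\in\HH_m$. So for each $v\in\FF$ there is $g_1$ with
\begin{equation}\label{e:first}
\|g_1\|\le e^{6\Lambda}\|v\|,\qquad
\|v-U_{\delta,T}\cD_1g_1\|\le e^{-9\Lambda}\|v\| .
\end{equation}

By Lemmas \ref{l:Z} and \ref{l:hol}, $|X^x_T|\le m^{1/8}$ outside an event of
probability $m^{-c}$. Both $X^x_T$ and $\FF$ are measurable functions of the noise
up to time $T$. Conditionally on that noise, apply Lemma \ref{l:stage} on $[T,2T]$ with
$j=m$ and this $\FF$. Now $\nu m^{-11/20}<1$, so the new subspace is all of $\HH_m$.

Let $\|y\|=1$ and $y'=U_{0,T+\delta}y$. Let $f=\cP y'$, where $\cP$ belongs to
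$U_{T+\delta,2T}$ and the cutoff $m$. By \eqref{e:fast}, $\|f\|\le C$ and
$\|U_{T+\delta,2T}(y'-f)\|\le Ce^{-4\Lambda}$. By the lemma, there are $v\in\FF$ and
$g_2$ with $\|v\|+\|g_2\|\le Ce^\Lambda$ and
\[
\|U_{T+\delta,2T}(f-U_{T,T+\delta}v-\cD_2g_2)\|\le Ce^{-2\Lambda}.
\]
Choose $g_1$ for this $v$ by \eqref{e:first}. Then $g=-(g_1,g_2)$ has norm at most
$Ce^{7\Lambda}$, and the total error is at most $Ce^{-2\Lambda}$.
\end{proof}

\subsection{Proof of the strong Feller property}\label{s:SF}

For $f:\HH\to[0,1]$ put $\osc_\e f:=\sup\{|f(x)-f(y)|:\|x-y\|\le\e\}$. Let
$\e_m:=\exp(-40m^{8/5})$ and $m':=\lfloor1.005\,m\rfloor$.

\begin{proposition}\label{p:osc}
There is a time $T_m\le m^{-c}$ such that, for all Borel $f:\HH\to[0,1]$,
\[
\osc_{\e_m}(P_{T_m}f)\le\osc_{\e_{m'}}f+m^{-c}.
\]
\end{proposition}

\begin{proof}
\step1 (Reduction.) Run two solutions, initially at distance at most $\e_m$, with the
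same noise for a time $m^{-c_1}$, where $c_1>0$ is small. By Lemmas \ref{l:Z} and
\ref{l:apriori}, with probability at least $1-m^{-c}$ their endpoints $x,y$ satisfy
\begin{equation}\label{e:xy}
|x|,|y|\le m^{1/10},\qquad|x-y|\le m\e_m .
\end{equation}
Take $T_m=m^{-c_1}+2T$. By the Markov property and symmetry, it suffices to show that
\eqref{e:xy} implies
\begin{equation}\label{e:goal}
P_{2T}f(y)\ge P_{2T}f(x)-\osc_{\e_{m'}}f-m^{-c}.
\end{equation}

\step2 (A shift of the noise.) Let $Z^\circ:=Z-Z^{\sg}$, now with $\sg\in K^{2n}$. Let
$\cO$ be the convex open set $\{g\in K^{2n}:\sup_t|\psi^g_t|<1\}$. By Kolmogorov's
maximal inequality and Lemma \ref{l:Z}, with probability at least $1-m^{-c}$ the
following hold: $S$ is good in both windows, $\sg\in\cO$, and
$\|Z^\circ\|_{q,2T}\le C$.

Fix such $S$ and $Z^\circ$. For the solution with data $(x',Z^\circ+Z^g)$, put
$\Phi(x',g):=Z^g_{2T}+Y_{2T}$. Then $X^{x'}_{2T}=Z^\circ_{2T}+\Phi(x',\sg)$. By Lemma
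\ref{l:hol}, $\Phi$ is holomorphic and bounded by $m$ for complex $x',g$ with
$|x'|<3m^{1/10}$ and $\sup_t|\psi^g_t|<3$. By Cauchy's estimates, its first and second
derivatives are at most $s^{-C}$ when $|x'|\le2m^{1/10}$ and $\sup_t|\psi_t^g|\le2$.

At $(x,g)$ the first derivatives are $U:=U_{0,2T}$ and $\widehat\cD$. For $g\in\cO$
define
\[
\Psi(g):=-\big(\widehat\cD^*\widehat\cD+e^{-18\Lambda}\big)^{-1}\widehat\cD^*U(y-x).
\]
This is the minimizer of
$g'\mapsto\|U(y-x)+\widehat\cD g'\|^2+e^{-18\Lambda}\|g'\|^2$. On $\cO$,
\[
\|\Psi\|+\|D\Psi\|\le s^{-C}e^{36\Lambda}m\e_m\le e^{-3\Lambda}.
\]
Since $\cO$ is convex, $g\mapsto g+\Psi(g)$ is a diffeomorphism of $\cO$ onto its image.
Let $p$ be the conditional density of $\sg$. The dimension of $K^{2n}$, the norm of
$\Sigma^{-1}$, and $\sup_{g\in\cO}\|g\|$ are all at most $s^{-C}$. Therefore
\begin{equation}\label{e:dens}
p(g+\Psi(g))\,|\det(I+D\Psi(g))|\ge(1-e^{-\Lambda})\,p(g),\qquad g\in\cO .
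\end{equation}

\step3 (Comparison of the endpoints.) Let $\cO'\subset\cO$ be the set of $g$ for which
the conclusion of Proposition \ref{p:linear} holds. On $\cO'$, minimality gives
\[
\|U(y-x)+\widehat\cD\Psi\|\le\sqrt2\,e^{-\Lambda}\|y-x\|,\qquad
\|\Psi\|\le\sqrt2\,e^{8\Lambda}\|y-x\| .
\]
By Taylor's formula and $40(1.005)^{8/5}<40.5$,
\[
\|\Phi(y,g+\Psi(g))-\Phi(x,g)\|
\le\sqrt2\,e^{-\Lambda}m\e_m+s^{-C}e^{16\Lambda}(m\e_m)^2
\le e^{-40.5\Lambda}\le\e_{m'} .
\]
Changing variables and using \eqref{e:dens}, we get
\[
\E\big[f(X^y_{2T})\,\big|\,S,Z^\circ\big]\ge
\int_{\cO'}f\big(Z^\circ_{2T}+\Phi(x,g)\big)\,p(g)\,\dif g
-\osc_{\e_{m'}}f-e^{-\Lambda}.
\]
Take expectations. By Step 2 and Proposition \ref{p:linear}, the events we have
discarded have total probability at most $m^{-c}$. This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:erg}(i)]
Let $m_0$ be the largest integer with $\e\le\e_{m_0}$. It is of order
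$(\log1/\e)^{5/8}$. Put $m_{i+1}=m_i'$. This sequence grows geometrically, so
$\sum_iT_{m_i}\le Cm_0^{-c}$ and $\sum_im_i^{-c}\le Cm_0^{-c}$.

Let $t\ge\sum_iT_{m_i}$, and let $f:\HH\to[0,1]$ be Lipschitz. Iterating Proposition
\ref{p:osc}, we obtain
\[
\osc_\e(P_tf)\le\osc_{\e_{m_i}}\big(P_{t-T_{m_0}-\dots-T_{m_{i-1}}}f\big)+Cm_0^{-c}.
\]
By \eqref{e:lip}, the first term on the right is at most
$e^{|\kappa|t}\operatorname{Lip}(f)\,\e_{m_i}$, which tends to $0$ as $i\to\infty$.
The total variation distance is the supremum of $|\mu(f)-\mu'(f)|$ over Lipschitz
$f:\HH\to[0,1]$. This proves the estimate, and hence the strong Feller property.
\end{proof}

\section{Irreducibility}

Write $x\leadsto y$ if, for every neighborhood $O$ of $y$ in $\HH$, we have
$P_t(x,O)>0$ for some arbitrarily small $t>0$. By \eqref{e:lip}, this relation is
closed in $\HH\times\HH$, and $P_t(\cdot,O)$ is lower semicontinuous for open $O$. By
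the Markov property, the relation is therefore transitive.

\begin{lemma}\label{l:sat}
We have $x\leadsto y$ for all $x,y\in\HH$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of trigonometric polynomials $f\in\HH$ such that
$x\leadsto x+af$ for all $x\in\HH$ and $a\in\R$. It is a vector space. Since the
relation is closed, it is enough to check this property for smooth $x$.

\step1 ($K\subset\mathcal G$.) Given $S$, the pair $(Z|_{[0,t]},Z_t)$ is a centered
Gaussian element of $L^q(0,t;\BB)\times\HH$. Its support contains its Cameron--Martin
space. In particular, for $f\in K$ it contains the convolution $\sZ$ of the
semigroup with the differential of the path $r\mapsto(S_r/S_t)f$. By the continuity in
Lemma \ref{l:hol}, the endpoint of the solution with data $(x,\sZ)$ lies in the
support of $P_t(x,\cdot)$ whenever this solution exists.

We have $\sup_r|\sZ_r|\le C|f|$ and $|\sZ_t-f|\le Ct|f|$, uniformly in $S$. By Lemma
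\ref{l:hol}, the endpoint tends to $x+f$ as $t\to0$. Hence $K\subset\mathcal G$. The
choice $f=0$ also shows that the solution without noise lies in the support.

\step2 (If $f\in\mathcal G$, then $\Pi(f^3)\in\mathcal G$.) Let $x$ be smooth, and let
$u$ be the solution without noise started at $x+t^{-1/3}f$. By Lemma \ref{l:hol} with
$R$ of order $t^{-1/3}$, it exists on $[0,t]$ for small $t$. Moreover
$\sup_{r\le t}|t^{1/3}u_r-f|\to0$ as $t\to0$. Then \eqref{e:mild} gives
\[
u_t-t^{-1/3}f\to x-\Pi(f^3).
\]
Now $x\leadsto x+t^{-1/3}f$, the point $u_t$ lies in the support of
$P_t(x+t^{-1/3}f,\cdot)$, and $u_t\leadsto u_t-t^{-1/3}f$. Hence
$x\leadsto x-\Pi(f^3)$. Replacing $f$ by its real multiples proves the claim.

\step3 By polarization, the complexification of $\mathcal G$ is closed under
$(f_1,f_2,f_3)\mapsto\Pi(f_1f_2f_3)$. Following the sequences of Lemma \ref{l:path}, we
see that it contains every $\se_l$, $l\in\Z_\Pi$. So $\mathcal G$ is dense in $\HH$, and
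the lemma follows because the relation is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:erg}(ii)]
We may assume that $O$ is the open ball $B(y,3\varrho)$ with $y$ smooth. Choose $\e<t$
so small that $e^{|\kappa|\e}\le2$ and the solution without noise started at $y$ stays
in $B(y,\varrho)$ during $[0,\e]$. By Step 1 above and \eqref{e:lip}, $P_r(y',O)>0$ for
all $y'\in B(y,\varrho)$ and $r\le\e$.

By Lemma \ref{l:sat}, for each $x'\in\HH$ there is $t'<\e$ with
$P_{t'}(x',B(y,\varrho))>0$. Hence $P_\e(x',O)>0$ for all $x'$, and so $P_t(x,O)>0$.
\end{proof}

\section{LDP for the occupation measure}

\subsection{The hyper-exponential recurrence criterion}

Let $X$ be a c\`adl\`ag Markov process on a Polish space $E$, with laws $\PP_x$. Let $Q$
be a stationary law on $D([0,\infty);E)$ and $\bar Q$ its stationary extension to
$D(\R;E)$. Let $\mathcal H(Q)$ be the $\bar Q$-expectation of the relative entropy, on
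$\sigma(X_r:0\le r\le1)$, of $\bar Q(\,\cdot\mid X_r,\,r\le0)$ with respect to
$\PP_{X_0}$. The Donsker--Varadhan entropy is
\begin{equation}\label{e:J}
J(\mu):=\inf\{\mathcal H(Q):Q\text{ stationary},\ Q(X_0\in\cdot)=\mu\}.
\end{equation}
For $\cK\subset E$, put $\tau_\cK:=\inf\{t\ge0:X_t\in\cK\}$ and
$\tau^{(1)}_\cK:=\inf\{t\ge1:X_t\in\cK\}$. We use Wu's criterion
\cite[Theorem 2.1]{Wu}, in the form given in \cite[Theorem 3.2]{Gou} and
\cite[Theorem 5.1]{WX}.

\begin{theorem}[Wu]\label{t:Wu}
Suppose that, for every $t>0$, $P_t$ is strong Feller and $P_t(x,O)>0$ for all $x$ and
all nonempty open $O$. Let $\mathcal A\subset\cM_1(E)$. Suppose that for each
$\lambda>0$ there is a compact set $\cK$ with
\[
\sup_{\nu\in\mathcal A}\E_\nu e^{\lambda\tau_\cK}<\infty,\qquad
\sup_{x\in\cK}\E_xe^{\lambda\tau_\cK^{(1)}}<\infty .
\]
Then {\rm(a1)--(a3)} hold on $\cM_1(E)$, with $\nu$ ranging over $\mathcal A$.
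\end{theorem}

\subsection{Sufficiency of the condition}\label{s:suff}

We have $X^x_1=Y_1^x+Z_1$, and the law of $Z_1$ is tight in $\HH$. By Lemma
\ref{l:apriori}, $\|Y_1^x\|_\VV$ is bounded by a finite random variable which does not
depend on $x$. The embedding $\VV\subset\HH$ is compact. Hence for each $\e>0$ there is
a compact set $\cK_\e\subset\HH$ with
\begin{equation}\label{e:tight}
\sup_{x\in\HH}P_1(x,\HH\setminus\cK_\e)\le\e .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:erg}(iii)]
By (i), there is an open ball $O$ such that $\|P_1(x,\cdot)-P_1(y,\cdot)\|_\TV\le1/2$
for $x,y\in O$. By (i) and (ii), $P_1(\cdot,O)$ is continuous and positive, so it is
bounded below on $\cK_{1/2}$. With \eqref{e:tight}, this gives
$p:=\inf_xP_2(x,O)>0$. Therefore
\[
\sup_{x,y}\|P_3(x,\cdot)-P_3(y,\cdot)\|_\TV\le1-p/2 .
\]
Thus $P_3$ is a strict contraction on $\cM_1(\HH)$ in total variation. Its fixed point
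is invariant for the whole semigroup, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ldp} when \eqref{G} holds]
Given $\lambda>0$, take $\cK=\cK_\e$ with $\e=e^{-2\lambda}$. By \eqref{e:tight} and the
Markov property, for every initial law $\nu$ and every integer $k\ge1$,
\[
\PP_\nu(\tau_\cK^{(1)}>k)\le\PP_\nu(X_1,\dots,X_k\notin\cK)\le e^{-2\lambda k}.
\]
Since $\tau_\cK\le\tau_\cK^{(1)}$, both moment conditions of Theorem \ref{t:Wu} hold with
$\mathcal A=\cM_1(\HH)$. Its other hypotheses are Theorem \ref{t:erg}(i) and (ii).
\end{proof}

\subsection{Necessity of the condition}

\begin{proof}[Proof of Theorems \ref{t:erg} and \ref{t:ldp} when \eqref{G} fails]
Either $\cZ\subset d\Z$ for some $d\ge2$, or all elements of $\cZ$ are odd. Put
$\mathcal Su:=u(\cdot+1/d)$ in the first case, and $\mathcal Su:=-u(\cdot+1/2)$ in the
second. This isometry commutes with $A$ and $N$ and fixes $Z$. Hence
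$\mathcal SX^x=X^{\mathcal Sx}$. The set $\HH^{\mathcal S}$ of its fixed points is a
proper closed subspace of $\HH$, and a solution started there stays there.

Let $x\notin\HH^{\mathcal S}$. The difference $v=X^x-X^{\mathcal Sx}$ is continuous in
$\HH$, so $v_{t_0}\ne0$ for all small $t_0>0$. It solves \eqref{e:diff}, and
$V\in L^2(t_0,t;C(\T))$ for every $t>t_0$, by Lemmas \ref{l:Z} and \ref{l:apriori}.
Suppose that $v_t=0$. For all large $j$, Lemma \ref{l:gap} applies on $[t_0,t]$ and
gives $\cP v_{t_0}=0$. By \eqref{e:fast}, $\|\pi_jv_{t_0}\|\le\|\pi^jv_{t_0}\|/10$.
Letting $j\to\infty$ gives $v_{t_0}=0$, a contradiction. So, almost surely, $X^x$ never
enters $\HH^{\mathcal S}$.

It follows that $P_t1_{\HH^{\mathcal S}}=1_{\HH^{\mathcal S}}$, which is discontinuous.
Also $P_t(0,\cdot)$ and $P_t(x,\cdot)$ are mutually singular for all $t$. This completes
Theorem \ref{t:erg}.

Finally, the set $F=\{\mu:\mu(\HH^{\mathcal S})=1\}$ is $\tau$-closed, and it is
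contained in the $\tau$-open set $G=\{\mu:\mu(\HH^{\mathcal S})>1/2\}$. Since
$\PP_0(\cL_t\in F)=1$, (a3) forces $\inf_FJ=0$. Since $\PP_x(\cL_t\in G)=0$, (a2) forces
$\inf_GJ=\infty$. These two conclusions are incompatible.
\end{proof}

\end{document}
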